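# Exact distances in fully dynamic unweighted planar graphs in $n^{4/7+o(1)}$ time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic data structure for exact distance queries in an unweighted undirected planar graph under online edge insertions and deletions. Both the amortized update time and the query time are $n^{4/7+o(1)}$. The best previous bound, $\tilde O(n^{2/3})$, goes back to Fakcharoenphol and Rao (2001). Updates need only preserve planarity, not an embedding. The improvement remains polynomial for integer weights up to $n^{1/3-\varepsilon}$.

## 1. Introduction

In the dynamic planar distance problem, edges of an $n$-vertex planar graph are inserted and deleted online, and a query asks for the exact distance between two vertices. Das, Probst Gutenberg and Wulff-Nilsen [5] call it "maybe the most notorious open problem in planar dynamic graph algorithms".

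**Previous results.** Fakcharoenphol and Rao [6] achieved $\tilde O(n^{2/3})$ time per operation. More generally, update time $\tilde O(t)$ is possible with query time $\tilde O(n/\sqrt t)$. Later work [9, 13, 15] improved logarithmic factors. In October 2026, Karczmarz and Włodarczyk [14] obtained $O(n^{0.664})$ for directed reachability and recorded that $2/3$ is still the best exponent for exact distances.

Better bounds are known for relaxations: $\tilde O(\sqrt n)$ for offline weight updates or weight decreases only [5], and $n^{o(1)}$ for $(1+\varepsilon)$-approximate undirected distances [7].

No better exponent was known for unweighted undirected graphs. There the OMv conjecture gives a lower bound of $n^{1/3-o(1)}$ [1]. Abboud, Gawrychowski, Mozes and Weimann [2] showed that unweighted planar metrics compress better than weighted ones, and left open whether this leads to faster dynamic algorithms.

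**New result.** We break the $n^{2/3}$ barrier for these graphs.

**Theorem 1.** *Let $1\le W\le\lambda\le n^{1/3}$ be integers. Consider an undirected $n$-vertex graph $G$, initially edgeless, with edge weights in $\{0,\dots,W\}$. There is a deterministic data structure that supports*

- *arbitrary planarity-preserving edge insertions and deletions in amortized time $\lambda^2n^{o(1)}$, and*
- *exact distance queries in worst-case time $n^{1+o(1)}\sqrt W/\lambda^{3/2}$.*

For $\lambda=\lfloor n^{2/7}W^{1/7}\rfloor$, both bounds are $n^{4/7+o(1)}W^{2/7}$. For unweighted graphs and every update time $t\le n^{2/3}$, the query time drops from $n/t^{1/2}$ to $n/t^{3/4}$, up to $n^{o(1)}$ factors.

**The idea.** To compute the girth of segment intersection graphs, Chan and Yu [4] split a separator of an $r$-vertex planar graph into two parts. The first has size $p$ and consists of paths, so distances have bounded differences along it and min-plus products are fast. The second has size $r/p$ and is handled by brute force.

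We use this trade-off with $p=r^{2/3}$. Our separators cross faces of total length about $r^{2/3}$, together with about $r^{1/3}$ faces of arbitrary length, and they cut only about $\sqrt r$ edges (Section 5). Each part contributes about $r^{2/3}$ numbers to the description of the boundary distances. We show how to merge such descriptions in near-linear time (Sections 3 and 4). Updating a region then costs $r^{2/3}$ rather than $r$, while a query still costs $n/\sqrt r$ (Section 6).

**Tools.** The notation $\tilde O$ hides factors polylogarithmic in $n$, and $n$ is assumed large. Distances between vertices $a,b,c,e$ that appear in this cyclic order on a face satisfy the *crossing inequality*
$$d(a,c)+d(b,e)\ \ge\ \max\{d(a,b)+d(c,e),\ d(a,e)+d(b,c)\}.\tag{1}$$
Besides standard data structures, we use three results.

**(T1) Sparse Monge products** [8], extending Tiskin [17]. Call a matrix *Monge* if its mixed differences $A_{i,j}+A_{i+1,j+1}-A_{i,j+1}-A_{i+1,j}$ are all $\le0$ or all $\ge0$. Represent it by its first row, its first column and its nonzero mixed differences. The min-plus product $A\star B$ of Monge matrices is Monge. Its representation, with $\tilde O(1)$-time access to entries, can be computed in time near-linear in the sizes of the two representations. (Reference [8] treats the sign $\le0$. For the other cases, reverse the rows of $A$ or the columns of $B$.)

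**(T2) FR-Dijkstra** [6, 13]. Consider a union of nonnegatively weighted cliques with $k$ vertices in total, counted with multiplicity. Suppose each clique satisfies (1) in a given cyclic order, and the minimum weight from a vertex to an interval of that order can be found in $\tilde O(1)$ time. Then single-source distances can be computed in $\tilde O(k)$ time.

**(T3) Dynamic embeddings** [12]. Starting from an edgeless graph, an embedding of a fully dynamic planar graph can be maintained deterministically with $\tilde O(1)$ amortized time and $\tilde O(1)$ amortized *flips* per update. A flip detaches a subgraph that is attached by a contiguous run of edges at each of one or two vertices, possibly mirrors it, and reattaches it.

## 2. Discs and networks

A **disc** is a cyclic sequence of **ports** $x_0,\dots,x_{k-1}$, with a **gap** $g_i$ between $x_i$ and $x_{i+1}$, and a set of **chords**. A chord joins two distinct gaps and has a positive integer weight. The distance $d(x,y)$ is the total weight of the chords separating $x$ from $y$. These are the circular split metrics of [3], and they satisfy (1).

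The **length** $|g_i|=d(x_i,x_{i+1})$ is the total weight of the chords ending in $g_i$. Distances determine the chords. Indeed, the total chord weight between disjoint intervals $g_a,\dots,g_{b-1}$ and $g_c,\dots,g_{e-1}$ is
$$\tfrac12\big(d(x_a,x_c)+d(x_b,x_e)-d(x_a,x_e)-d(x_b,x_c)\big).\tag{2}$$

A **network** is a set of discs together with **links**, which are disjoint pairs of ports joined at distance zero. Unlinked ports are **free**. Regard discs as vertices, links as edges and free ports as dangling half-edges. We always require two properties:

- The cyclic orders embed every component in a sphere.
- The network is *even*: every closed walk through ports has even length.

A **hole** is a face containing a free port. An **arc** is the sequence of gaps along a hole from one free port to the next. The length of an arc or face is the total length of its gaps.

A connected subnetwork may be replaced by any connected network that has the same free ports, the same distances between them, and arcs joining the same pairs of ports. This preserves distances and evenness. It preserves planarity by Euler's formula.

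The next definition expresses the Chan–Yu split. A disc or network has **type $(\ell,q)$** if, apart from at most $q$ *heavy* gaps, its gaps satisfy $\sum_g(1+|g|)\le\ell$. Every chord either ends in a non-heavy gap or joins two heavy gaps. Hence *a disc of type $(\ell,q)$ has $O(\ell+q^2)$ ports and chords*. Discarding ports of a disc merges gaps and preserves the type.

**Lemma 2.**

(a) *In a connected network with one hole, the distances between free ports form a disc. Its gaps are no longer than the corresponding arcs, so it has the type of the network.*

(b) *In time near-linear in the number of ports and chords, we can pass from the chords of a disc to an $\tilde O(1)$-time oracle for distances and interval minima, and from an $\tilde O(1)$-time distance oracle to the chords.*

*Proof.* (a) In each disc, draw a chord of weight $\alpha$ as $\alpha$ straight segments, all in general position. In the adjacency graph of the cells, the distance between two cells is the number of segments separating them. So the network is realized by a plane graph with all free ports on one face, and (1) holds.

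Define chord weights by applying (2) to pairs of single gaps. They are nonnegative by (1) and integral by evenness. Their sum over the chords separating two ports telescopes to the distance between those ports. The bound on gaps is the triangle inequality.

(b) In passing from the row $d(x_i,\cdot)$ to $d(x_{i+1},\cdot)$, each chord at $g_i$ causes $O(1)$ interval additions. A persistent segment tree therefore stores all rows.

Conversely, partition the pairs of distinct gaps dyadically into $O(k)$ products of disjoint intervals. Evaluate (2) on each product, and recursively bisect those of nonzero weight. ∎

## 3. Merging networks with one hole

**Theorem 3.** *For a connected network of type $(\ell,q)$ with one hole, the disc on its free ports can be computed in $\tilde O(\ell+q^2)$ time.*

*Proof.* First apply only the links of a spanning tree. Distances in this tree of discs can be evaluated in $\tilde O(1)$ time using ancestor queries and sums along root paths. Lemma 2 therefore gives a single *initial disc* of type $(\ell,q)$. The remaining links, which we call *pending*, are noncrossing, and none of them separates two free ports.

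Call an interval $Z$ of ports *closed* if every pending link meeting $Z$ has both ends in $Z$, and every port of $Z$ between those ends also belongs to a pending link. Listing all ports starting from a free one gives a closed interval.

We describe a procedure $\mathrm{Close}(d,Z)$. It applies the pending links in a closed interval $Z=(z_1,\dots,z_m)$ and returns the disc $d'$ on the remaining ports. If $m\le8$, each value of $d'$ takes $O(1)$ queries to $d$, and Lemma 2(b) applies. Otherwise let $X$ be the interval of ports outside $Z$, and proceed in three steps.

**Step 1: cut off $Z$.** Call a chord *inner* if both its gaps lie between consecutive ports of $Z$. Let $d^{\rm out}$ be $d$ without the inner chords. Let $\eta_i$ be the weight of the inner chords separating $z_i$ from $z_1$, and put $p_i=d^{\rm out}(z_1,z_i)$. Then $d^{\rm out}=d$ on $X$, and for $a\in X$,
$$d^{\rm out}(z_i,z_j)=|p_i-p_j|,\qquad d(a,z_i)=d^{\rm out}(a,z_i)+\eta_i .$$

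Form a disc $d^{\rm in}$ on the ports $z_1,\dots,z_m,v_m,\dots,v_1$, where the $v_i$ are new. It contains the inner chords. For each $i<m$ it also has chord weight $p_{i+1}-p_i$ between the gaps $z_iz_{i+1}$ and $v_{i+1}v_i$. Then $d^{\rm in}=d$ on $Z$, and
$$d^{\rm in}(v_i,v_j)=|p_i-p_j|,\qquad d^{\rm in}(v_i,z_j)=|p_i-p_j|+\eta_j .$$
So identifying each $v_i$ with the port $z_i$ of $d^{\rm out}$ reproduces $d$ on $Z\cup X$. We may therefore apply the links inside $d^{\rm in}$.

**Step 2: recurse.** If some link in $Z$ spans more than $m/2$ ports, counting its ends, let $I$ be the set of ports strictly inside the innermost such link. Otherwise let $I=Z$.

The interval $I$ is a concatenation of unlinked ports and maximal intervals spanned by a link, each of size at most $m/2$. Split $I$ into three closed intervals: the member containing its middle port, everything before it, and everything after it. Each has at most $m/2$ ports.

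Starting from $d^{\rm in}$, call Close on these three intervals in turn. If $I\ne Z$, all ports of $I$ have now disappeared. In that case make a fourth call on $Z\setminus I$, which has at most $m/2+2$ ports. The result is a disc $M$ on the $v_i$ and the set $F$ of unlinked ports of $Z$.

**Step 3: glue back.** Put $A(a,i)=d^{\rm out}(a,z_i)$ for $a\in X$. Since $M(v_i,v_j)\le|p_i-p_j|$, a shortest path never needs to leave $M$ and return. Hence $d'=M$ on $F$, and for $a,b\in X$ and $f\in F$,
$$d'(a,f)=\min_i\big(A(a,i)+M(v_i,f)\big),$$
$$d'(a,b)=\min\Big\{d(a,b),\ \min_{i,j}\big(A(a,i)+M(v_i,v_j)+A(b,j)\big)\Big\}.\tag{3}$$

By (2), the distances between two disjoint intervals of a disc form a Monge matrix with at most one nonzero mixed difference per chord. So (T1) evaluates the first formula.

For (3), define
$$N(i,j)=\begin{cases}M(v_i,v_j)&i\le j,\\ p_j-p_i&i\ge j.\end{cases}$$
The mixed difference of $N$ at $(i,j)$ is twice a chord weight of $M$, or zero, if $i<j$. It is $p_{i+1}-p_i-M(v_i,v_{i+1})\ge0$ if $i=j$, and zero if $i>j$. So $N$ is Monge, with at most $m$ more nonzero mixed differences than $M$ has chords.

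Name two distinct ports of $X$ so that $a,z_1,z_m,b$ are in cyclic order. For $i>j$, inequality (1) for $d^{\rm out}$ gives
$$A(a,i)+A(b,j)\ \ge\ \max\{A(a,j)+A(b,i),\ d(a,b)+p_i-p_j\}.$$
By the first bound, the terms with $i>j$ are unnecessary in (3). By the second, they are at least $d(a,b)$ when $M$ is replaced by $N$. Thus
$$d'(a,b)=\min\{d(a,b),\ (A\star N\star A^{T})(a,b)\}.$$
Now (T1) gives an oracle for $d'$, and Lemma 2(b) gives its chords.

**Running time.** The recursion has depth $\tilde O(1)$. At each depth, the intervals $Z$ are disjoint sets of ports of the initial disc.

The gaps between consecutive ports of $Z$ are initial gaps whose lengths have not increased, except for at most one gap per ancestor call. Let $(\ell_Z,q_Z)$ be the contribution of these initial gaps to $(\ell,q)$. Then $d^{\rm in}$ has type $(2\ell_Z,\,2q_Z+\tilde O(1))$. By Lemma 2(a), so does every disc obtained from it in Step 2.

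The nonrecursive work of a call is near-linear in the descriptions of $d$, $M$ and $d'$. Charge $M$ to the call itself, and charge $d$ and $d'$ to its parent. For the root, $d$ and $d'$ have type $(\ell,q)$. Each call is charged $\tilde O(\ell_Z+q_Z^2+1)$, which sums to $\tilde O(\ell+q^2)$ at each depth. ∎

## 4. Merging networks with two holes

A long thin cylinder forces us to allow two holes. We represent such a network by one disc with loops, in a form whose complexity depends only on the boundary.

**Theorem 4.** *Let $K$ be a connected network of type $(\ell,q)$ with two holes. In $\tilde O(\ell+q^2)$ time we can compute a network consisting of one disc and some links, with the same free ports and the same distances between them, such that:*

1. *Each arc of $K$ corresponds to an arc between the same ports that has at most two gaps and no greater length.*
2. *Each face other than the holes has two gaps. All but one of these faces correspond bijectively to the arcs of $K$, and each is at most twice as long as its arc.*

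*Proof.* **Step 1: unroll $K$.** Call the holes top and bottom. Cut the $s$ links of a simple dual path between them. The result is connected and has one hole, so Theorem 3 turns it into a disc.

Chain copies of this disc, indexed by $\mathbb Z$, along the cut links. Let $\tilde d$ be distance in the chain. Top ports and bottom ports are each ordered from left to right, and $x+1$ denotes the translate of $x$ by one copy. A distance in $K$ is the minimum of $\tilde d$ over the lifts of the two ports.

Take a shortest walk in the chain that uses the fewest links. We claim that it goes at most $s^2$ copies beyond its endpoints. Otherwise take a farthest point of the walk. For each boundary between copies that separates this point from both endpoints, record the link last crossed before the point and the link first crossed after it. Two boundaries record the same pair of cut links. Replacing the outer excursion by a translate of the inner one saves links and adds no length, a contradiction.

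By Lemma 2(a), $\tilde d$ is therefore a disc on every finite set of top and bottom ports.

For the ports of $O(1)$ copies with indices $O(s)$, this disc can be computed in $\tilde O(\ell+q^2)$ time. Indeed, a block of $2^i$ copies with its top and bottom ports discarded is a disc of type $(\ell,q+2)$. Theorem 3 computes these blocks by doubling. One more application joins the chosen copies with $\tilde O(1)$ blocks that fill the spaces between them and the two margins.

**Step 2: align the holes.** For a top port $x$ and a bottom port $y$, put
$$\gamma(x,y)=\tilde d(x,y+1)-\tilde d(x,y)=\tilde d(x-1,y)-\tilde d(x,y).$$
By (1), $\gamma$ is nonincreasing in $x$ and nondecreasing in $y$.

Let $t$ and $b$ be the first top and bottom ports of copy 0. The function $j\mapsto\tilde d(t,b+j)$ is convex. It has a minimizer $j^*\in[-s,s]$, because some shortest path in $K$ uses each link at most once. Find $j^*$ by binary search.

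Put $t_j=t+j$ and $b_j=b+j^*+j$. Let $P_j$ consist of the top ports of copy $j$ and the bottom ports of copy $j^*+j$.

*Every distance between free ports of $K$ is attained by lifts in equal or consecutive sets $P_j$.* To see this, let $x\in P_0$ be a top port and $y\in P_j$ a bottom port.

- If $j\ge1$, then $\gamma(x,y)\ge\gamma(t_1,b_1)\ge0$.
- If $j\le-2$, then $\gamma(x,y)\le\gamma(t_0,b_{-1})\le0$.

So some best lift of $y$ lies in $P_{-1}\cup P_0\cup P_1$.

For $x\le y$ on the same side, apply (1) to $x-1,\,x,\,y+j-1,\,y+j$. It shows that $j\mapsto\tilde d(x,y+j)$ is concave for $j\ge0$. Being nonnegative, this function is nondecreasing. So the nearest lift to the left or to the right is best.

**Step 3: build a new seam.** Take the disc on many consecutive sets $P_j$. Give each port a 0/1 vector that records its side of each chord, using $\alpha$ coordinates for a chord of weight $\alpha$. Then $\tilde d$ is Hamming distance, and every coordinate changes at most twice around the cyclic order. Conversely, any cyclic sequence of vectors with this property is a disc.

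Let $m_j(x)$ be the coordinatewise majority of $x$, $t_j$ and $b_j$. Let $S_j$ be the sequence of vectors $m_j(x)$ as $x$ runs through $t_j$, the top ports of $P_{j-1}$ from right to left, the bottom ports of $P_{j-1}$ from left to right, and $b_j$.

The sequence $S_j$ starts at $t_j$ and ends at $b_j$. A coordinate in which these two agree is constant along $S_j$. In any other coordinate $m_j(x)$ agrees with $x$, so that coordinate changes exactly once.

Let $E_j$ be the following cyclic sequence: the top ports of $P_j$ from left to right, then $S_{j+1}$, then the bottom ports of $P_j$ from right to left, then $S_j$ reversed. Up to repeated vectors, it arises from the original cyclic order by replacing the left stretch between $t_j,b_j$ with $S_j$, and the right stretch between $t_{j+1},b_{j+1}$ with $S_{j+1}$. Neither replacement adds a change in any coordinate, so $E_j$ is a disc.

Since distances determine chords, $E_j$ is determined by $\tilde d$ on $P_{j-1}\cup P_j\cup P_{j+1}$. All the $E_j$ are therefore translates of $E_0$. We compute $E_0$ chord by chord from the disc on $P_{-1}\cup P_0\cup P_1$. The output is $E_0$ with corresponding entries of $S_1$ and $S_0$ linked. These links are nested, so the output is plane.

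**Step 4: verify.** A walk in the output lifts to a walk through finitely many $E_j$, all of which lie isometrically in one Hamming cube. So distances do not decrease. The lift of a closed walk has the parity of some $\tilde d(t_0,t_j)$, which is even because $K$ is even. So the output is even.

Distances within one $P_j$ are present in $E_j$. Now let $x\in P_{j-1}$ and $y\in P_j$. The ports $x,t_j,y,b_j$ are in cyclic order. So in any coordinate where $x$ and $y$ agree, at least one of $t_j,b_j$ agrees with them, and hence so does $m_j(x)$. The route from $x$ to $y$ through $m_j(x)$ thus has length $\tilde d(x,y)$. By Step 2, distances do not increase.

Finally, the map $m_j$ does not increase Hamming distances, and consecutive top ports or consecutive bottom ports are joined by a lifted arc of $K$. This gives properties 1 and 2. The exceptional face lies where $S_j$ passes from top ports to bottom ports. ∎

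## 5. Separators with face costs

The next lemma uses the method of Lipton and Tarjan [16] to obtain a Euclidean-norm bound in the style of Gazit and Miller [10].

**Lemma 5.** *Let $R$ be a connected plane multigraph with positive face costs $c(f)$ and nonnegative vertex weights summing to 1. Suppose each edge costs at most the sum of the face costs on its two sides. Let $C(x)$ be at least the total cost of the edges at $x$, and put*
$$\Delta^2=\sum_f c(f)^2+\sum_{\deg x>3}C(x)^2 .$$
*In near-linear time we can find an edge set $Y$ of cost $O(\Delta)$, connected in the dual, such that every component of $R-Y$ containing an edge has weight at most $1/2$.*

*Proof.* **Reduction to degree 3.** Replace each vertex $x$ of degree above 3 by a cycle bounding a new face of cost $C(x)$, and put its weight on one cycle vertex. Let each edge cost the sum of its two face costs.

Given a solution for this graph, keep its original edges, and add all edges at each $x$ whose cycle it meets. The cost does not increase and the weight condition is preserved. The edges at $x$ form a dual closed walk through all faces around $x$, so dual connectivity is preserved too. We may thus assume maximum degree 3.

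**Levels.** Fix a face $f_0$ and a vertex $x_0$ on it. Compute a dual shortest-path tree, where $\delta(f)$ is the least total face cost of a path from $f_0$ to $f$, including both ends. Put $I(f)=[\delta(f)-c(f),\delta(f))$. Along a tree path these intervals are consecutive and disjoint.

Let $h(x)$ be the minimum of $\delta$ over the faces at $x$. Any two faces at $x$ are equal or adjacent, so $\delta(f)-c(f)\le h(x)\le\delta(f)$ whenever $x$ lies on $f$.

Since $\sum_f c(f)|I(f)|=\Delta^2$, each interval $[i\Delta,(i+1)\Delta)$ contains a threshold $\theta_i$ such that the faces with $\theta_i\in I(f)$ cost at most $\Delta$ in total.

**A balanced but long cut.** The edges outside the dual tree form a spanning tree $T$ of $R$. Let $z$ be a weighted centroid of $T$. Let $Y_0$ consist of the edges at $z$ and the at most three dual tree paths from the faces at $z$ to $f_0$.

The fundamental cut of an edge of $T$ is its fundamental cycle in the dual tree. So $Y_0$ contains every edge between different components of $T-z$. Hence every component of $R-Y_0$ other than the isolated vertex $z$ has weight at most $1/2$.

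**Short cuts around $z$.** Define $U(\theta)=V(R)$ for $\theta<h(x_0)$, and $U(\theta)=\emptyset$ for $\theta\ge h(z)$. Otherwise let $Q$ be the component of $z$ among the vertices with $h>\theta$, and let $U(\theta)$ be the complement of the component of $x_0$ in $R-Q$.

In this last case both $U(\theta)$ and its complement are connected, so the cut $\partial U(\theta)$ is a simple dual cycle. Each of its edges has one end with $h\le\theta$ and one with $h>\theta$. So each of its faces has $\theta\in I(f)$, and $\partial U(\theta_i)$ costs at most $2\Delta$. The cycle shares a face with each of the dual tree paths above. Otherwise the face boundaries along that path would connect $z$ to $x_0$ without crossing the cut.

**The cut $Y$.** By binary search, find consecutive thresholds $\theta<\theta'$ such that $U(\theta)$ has weight above $1/2$ and $U(\theta')$ does not. Let $Y$ consist of:

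- $\partial U(\theta)$ and $\partial U(\theta')$;
- on each dual tree path above, the subpath of faces whose intervals meet $[\theta,\theta']$;
- the edges at $z$, if $U(\theta')=\emptyset$.

Since $\theta'-\theta\le2\Delta$ and $c(f)\le\Delta$, the cost is $O(\Delta)$. Each nonempty cut meets all the subpaths. If $U(\theta')=\emptyset$, the subpaths start at the faces at $z$. So $Y$ is connected in the dual.

A component of $R-Y$ of weight above $1/2$ must lie in $U(\theta)\setminus U(\theta')$. On each dual tree path, the faces with intervals entirely above $\theta'$ have boundaries connected to $z$ without crossing $\partial U(\theta')$. These boundaries therefore lie in $U(\theta')$. Similarly, the boundaries of the faces with intervals entirely below $\theta$ lie outside $U(\theta)$. Also, each edge at $z$ is in $Y$ or has an end in $U(\theta')$.

The component thus contains no edge of $Y_0$, so it is the isolated vertex $z$. ∎

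From now on fix
$$\kappa=\lceil\sqrt{\lambda W}\rceil\le\lambda,\qquad \beta=2^{\lceil\sqrt{\log n}\rceil},\qquad \Lambda=\lceil\log^3n\rceil .$$

Let $H$ be a network without free ports whose faces have costs in $[\kappa,2\lambda]$. A gap has the cost of its face. A port costs the sum of the costs of the two gaps beside it. Let $C(x)$ be the total cost of the ports of disc $x$.

Suppose each disc also has a **size** $\sigma(x)$, and let $D\ge\lambda$. For a subnetwork $R$ of $H$, define
$$\omega(R)=\frac{\sum_{f\text{ not a hole}}c(f)^2+\sum_{x\text{ with more than 3 ports}}C(x)^2}{D^2}+\frac{\sum_x\sigma(x)}{\beta D}+\frac{\text{cost of the free ports}}{D}.$$
The sums range over the faces and discs of $R$. In our applications $\omega(R)\le n^{O(1)}$.

**Lemma 6.** *Let $R$ be connected with at most three holes, and suppose $C(x),\sigma(x)\le D$ for all its discs. In near-linear time we can cut links so that each resulting component $K$, called a **group**, has at most two holes and $\omega(K)=O(\log^2n)$. Both $\sum_K\omega(K)$ and the number of groups with two holes are $O(\omega(R)+1)$. If $R$ has no hole and $\omega(R)\le1$, nothing is cut.*

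*Proof.* To *split* a component $K$, apply Lemma 5 with cost $2\lambda$ on its holes. The cut costs $O(D\sqrt{\omega(K)+1})$, so the total of $\omega$ grows by $O(\sqrt{\omega(K)+1})$.

The cut is connected in the dual. Hence, in each new component, the new free ports and the ports of holes touched by the cut all lie in one face. Each untouched hole remains a hole of exactly one component.

If $K$ has three holes, split it with weight $1/3$ on one disc of each hole. A resulting component with a link retains at most one untouched hole, and a component without links has only one face. So all resulting components have at most two holes. Do this first for $R$ if necessary.

While some component has $\omega=\omega(K)>\log^2n$, perform a *round* on it. Distribute $\omega$ over its discs, assigning each face term to an incident disc. Each disc receives at most 4. Split according to these weights. At most one resulting component has three holes; split that one as above.

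Every component produced has value at most $\omega/2+O(\sqrt\omega)\le2\omega/3$, and together they have value $\omega(1+O(1/\log n))$. So the recursion has depth $O(\log n)$, and the total stays $O(\omega(R)+1)$. There are $O(\omega(R)+1)$ rounds, and each creates $O(1)$ components with more than one hole. ∎

## 6. The data structure

We maintain a hierarchy whose levels are rebuilt lazily, as in dynamic vertex sparsification (see [7]).

### 6.1 Reduction to a subcubic plane graph

Maintain an embedding of $G$ by (T3). Replace each vertex by a cycle of zero-weight edges with one **node** per incident edge. The resulting graph $G'$ has $O(n)$ nodes and maximum degree 3.

Each edge update or flip becomes $O(1)$ **primitive operations** on $G'$:

- insert or delete an edge, keeping the graph plane and subcubic;
- create or remove an isolated node;
- mirror a component.

For a flip, delete the $O(1)$ cycle edges at the affected corners, mirror the $O(1)$ detached components if required, and reconnect them. To implement mirroring, give each node an orientation bit, and toggle all bits of a component lazily in the Euler-tour trees of a dynamic spanning forest [11]. This takes $\tilde O(1)$ amortized time. It remains to support each primitive operation in amortized time $\lambda^2n^{o(1)}$.

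View a node as a disc in which the ports of edges $e,e'$ are at distance $w(e)+w(e')$. Then $G'$ is an even network. The graph distance between two distinct nodes is half the minimum of $w(e)+\mathrm{dist}(e,e')+w(e')$, taken over ports $e$ of the first node and $e'$ of the second.

Give each face $f$ and each node $x$ of $G'$ the cost and size
$$c(f)=\kappa+\min\Big\{\lambda,\sum_{g\in f}(1+|g|)\Big\},\qquad \sigma(x)=\sum_{g\in x}\big(1+\min\{\lambda,|g|\}\big).$$
The sum of $1+|g|$ over all gaps is $O(Wn)$. Therefore
$$\sum_f c(f)^2=O(\lambda Wn),\qquad\sum_x\sigma(x)=O(Wn),\qquad C(x),\sigma(x)\le12\lambda.\tag{4}$$

We store the cost of every gap. A primitive operation changes $O(1)$ faces. The cost of a gap can change only if its old or new face has fewer than $\lambda$ gaps. So $O(\lambda)$ costs change, and we find them in $\tilde O(\lambda)$ time by walking along these faces.

### 6.2 Pieces

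Put
$$L=1+\lceil\log_\beta\lambda\rceil,\qquad D_i=12\lambda\beta^{i-1},\qquad B_i=\Lambda Wn\,(\Lambda^2/\beta)^{i-1}.$$
Since $L=O(\sqrt{\log n})$, the quantities $\beta$, $2^L$ and $\Lambda^{2L}$ are all $n^{o(1)}$. Also $D_L\le12\beta\lambda^2$ and $B_L\le n^{1+o(1)}W/\lambda$.

We maintain a forest whose leaves are the nodes of $G'$. Its other members are **pieces**, which have levels in $\{1,\dots,L\}$ increasing towards the roots. The parent of each node has level 1.

A piece $x$ of level $j$ is one disc with some loops. The nodes below it induce a connected subnetwork $G_x$ of $G'$. We maintain this invariant:

> $x$ and $G_x$ have the same free ports, the same distances between them, and corresponding arcs. Each arc of $x$ is no longer than its arc in $G_x$, and has at most $2^j$ times as many gaps.

A piece is mirrored together with its nodes, so its orientation can be read from any one of them. Each piece stores its chords and the oracle of Lemma 2(b).

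A gap on an arc of $x$ gets the cost of the corresponding face of $G'$. A gap on any other face $f$ of $x$ gets cost $\kappa+\min\{\lambda,\text{length of }f\}$. This defines the cost $C(x)$.

The roots of the forest, linked by the edges of $G'$ between them, form the **root network**. In both $G'$ and the root network,
$$c(f)\ge\kappa+\min\{\lambda,\text{length of }f\}.\tag{5}$$

Whenever the cost of a gap of $G'$ changes, every piece above that gap receives a **charge** of $2^{L+1}\lambda$. Let $\chi(x)$ be the total charge received by $x$, and define
$$\sigma(x)=(\text{cost of }x\text{ when it was created})+\chi(x).$$
A gap cost changes by at most $\lambda$, so the invariant gives $C(x)\le\sigma(x)$ at all times. A piece of level $j$ is **overcharged** if $\chi(x)>D_j$.

To **coarsen** a connected subnetwork $R$ at level $i$, do the following:

1. Apply Lemma 6 with $D=D_i$.
2. Replace each group using Theorem 3 or Theorem 4. A group with no hole becomes an empty disc.
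3. Restore the cut links. Those with both ends in one group become loops.

Each group becomes a level-$i$ piece whose children are the discs of the group. At level 1, $R$ is a subnetwork of $G'$, and each new piece also stores its group. At higher levels, $R$ is a component of the root network.

The invariant holds because each arc of a group is replaced by at most two gaps of no greater total length. Roots without ports have size zero, and later coarsenings skip them. Each level multiplies the largest distance by at most $n^{O(1)}$, so all numbers have $\tilde O(1)$ bits.

**Lemma 7.** *Under the hypotheses of Lemma 6, coarsening $R$ at level $i$ takes $n^{o(1)}\sum_{x\in R}\sigma(x)$ time. Each new piece costs at most $\Lambda D_i$, and its children have total size at most $\Lambda\beta D_i$. The new pieces cost $O(D_i(\omega(R)+1))$ in total. Coarsening all components of a network $H$ without free ports gives total cost $O(D_i\,\omega(H))$.*

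*Proof.* A group has total size $S=O(\beta D_i\log^2n)$. By (5), each of its discs satisfies $\sigma(x)\ge\sum_{g\in x}(1+\min\{\lambda,|g|\})$. Declaring the gaps longer than $\lambda$ heavy, the group has type $(S,S/\lambda)$. Replacing it takes $\tilde O(S+S^2/\lambda^2)$ time. This is $n^{o(1)}S$, because $S\le n^{o(1)}\lambda^2$.

The free ports of a group cost twice the sum, over its arcs, of the cost of the face containing the arc. Each arc is replaced by at most two gaps, on a face whose cost does not increase, by (5).

Theorem 4 adds two further gaps per arc, each of at most twice that cost, again by (5). It also adds two gaps of cost at most $2\lambda$. So the piece made from $K$ costs $O(D_i\,\omega(K))$, plus $O(\lambda)$ if $K$ has two holes. The claims now follow from Lemma 6. ∎

### 6.3 Updates

To **open** a root of level at least 2, delete it, so that its children become roots. To open a root of level 1, replace it by coarsening its stored group afresh at level 1, with the current costs.

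To insert or delete an edge of $G'$, first isolate each endpoint $u$ in turn. Open the ancestors of $u$ from the top down. When opening the level-1 ancestor, first cut all links at $u$ and make $u$ a level-1 piece by itself. The at most three other components of the group have at most three holes each, and we coarsen each of them.

Now change the edge, recreate the one-node pieces of its endpoints, and issue the charges. No other piece has had its subnetwork changed. Finally call $\mathrm{Repair}(L)$. The other primitive operations only change orientation bits or add or remove a piece without ports.

The procedure $\mathrm{Repair}(i)$ is called only when all pieces have level at most $i$. It has three steps.

1. While some root is overcharged, open it.
2. If the roots have total size at most $2B_i$, return.
3. Otherwise **reset level $i$**. If $i=1$, discard all pieces and coarsen $G'$ at level 1. If $i>1$, delete all level-$i$ pieces, call $\mathrm{Repair}(i-1)$, and coarsen the root network at level $i$.

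The total size and the lists of roots needed here are maintained incrementally.

**Lemma 8.** *Every coarsening above satisfies the hypotheses of Lemma 6. After a reset of level $i$, the roots have total size at most $B_i$.*

*Proof.* At level 1 the hypotheses follow from (4). Moreover $\omega(G')=O(Wn/\lambda)$, so a reset gives total cost $O(Wn)\le B_1$.

Let $i>1$. By induction, after $\mathrm{Repair}(i-1)$ the roots have total size at most $2B_{i-1}$, and none is overcharged. So each root satisfies
$$C(x)\le\sigma(x)\le(\Lambda+1)D_{i-1}\le D_i.$$
Since $\sum_fc(f)^2\le\sum_xC(x)^2$, the root network $H$ has
$$\omega(H)\le\frac{4(\Lambda+1)D_{i-1}B_{i-1}}{D_i^2}+\frac{2B_{i-1}}{\beta D_i}=O\Big(\frac{\Lambda B_{i-1}}{\beta D_i}\Big).$$
By Lemma 7, the new pieces cost $O(\Lambda B_{i-1}/\beta)\le B_i$. ∎

**Lemma 9.** *Any $m$ primitive operations take $m\lambda^2n^{o(1)}$ time in total.*

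*Proof.* **Charges.** Each operation changes $O(\lambda)$ gap costs and charges at most $L$ pieces for each. So all charges sum to $m\lambda^2n^{o(1)}$.

**Openings.** We claim that opening a level-$j$ piece $x$ takes time $n^{o(1)}(D_j+\chi(x))$, and that the same expression bounds the total size of the resulting roots.

For $j\ge2$, the children had total size at most $\Lambda\beta D_j$ when $x$ was created. Every later charge to a child also went to $x$. This gives the claim.

For $j=1$, the stored group $K$ is unchanged except for the costs of its free ports. So $\omega(K)\le O(\log^2n)+\chi(x)/D_1$. Isolating a node adds $O(1)$ to this value, and Lemma 7 gives the claim.

Each operation opens at most $2L$ pieces to isolate its endpoints, and $D_j\le12\beta\lambda^2$. Every other opened piece has $D_j<\chi(x)$. No piece is opened twice. So the time for all openings, and the total size they release, are both $m\lambda^2n^{o(1)}$. Recreating the one-node pieces adds size $O(m\lambda)$.

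**Resets.** Let $\Gamma_i$ be the total size of the maximal pieces among those of level at most $i$. During $\mathrm{Repair}(i)$ it equals the total size of the roots.

Creating or deleting pieces of higher level does not change $\Gamma_i$. Lower levels are reset only inside a reset of level $i$. So between resets of level $i$, the quantity $\Gamma_i$ grows only through charges, openings and one-node pieces. Over the whole sequence this growth is $m\lambda^2n^{o(1)}$.

Initially $\Gamma_i=0$. After a reset $\Gamma_i\le B_i$, and the next reset requires $\Gamma_i>2B_i$. Hence level $i$ is reset at most $m\lambda^2n^{o(1)}/B_i$ times.

By Lemma 7, the coarsening in each reset takes $n^{o(1)}B_i$ time, using (4) if $i=1$ and $B_{i-1}\le\beta B_i$ otherwise. Deleting pieces is paid for by their creation. Summing over the $L$ levels proves the lemma. ∎

### 6.4 Queries

A query involving equal or isolated vertices is trivial. Otherwise choose nodes $u$ and $v$ of the two query vertices. Starting from the root network, temporarily replace each ancestor of $u$ or $v$ by its children. By the invariant, the resulting network has the same distances between the ports of $u$ and $v$ as $G'$.

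Each port costs at least $\kappa$. So the roots have at most $2B_L/\kappa$ ports. Each of the $O(L)$ replacements above level 1 adds at most $\Lambda\beta D_L/\kappa$ ports. Each replacement at level 1 adds at most $\Lambda\beta D_1$ ports. Since $\lambda\le n^{1/3}$, the total is
$$n^{o(1)}\Big(\frac{Wn}{\lambda\kappa}+\frac{\lambda^2}{\kappa}+\lambda\Big)\le\frac{n^{1+o(1)}\sqrt W}{\lambda^{3/2}}.$$

Run (T2) from the at most three ports of $u$, treating each disc and each link as a clique. This answers the query within the stated time. Together with Lemma 9 and Section 6.1, it proves Theorem 1. ∎

## 7. What remains open

For unweighted undirected planar graphs, a gap remains between our bound $n^{4/7+o(1)}$ and the conditional lower bound $n^{1/3-o(1)}$. The proof uses both the symmetry of distances and the small weights. It does not improve the exponent $2/3$ for directed graphs or for arbitrary weights.

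## References

1. A. Abboud, S. Dahlgaard. Popular conjectures as a barrier for dynamic planar graph algorithms. FOCS 2016. arXiv:1605.03797.
2. A. Abboud, P. Gawrychowski, S. Mozes, O. Weimann. Near-optimal compression for the planar graph metric. SODA 2018. arXiv:1703.04814.
3. H.-J. Bandelt, A. Dress. A canonical decomposition theory for metrics on a finite set. *Adv. Math.*, 1992.
4. T. M. Chan, Y. Yu. Computing the girth of a segment intersection graph. arXiv:2603.21585, 2026.
5. D. Das, M. Probst Gutenberg, C. Wulff-Nilsen. A near-optimal offline algorithm for dynamic all-pairs shortest paths in planar digraphs. SODA 2022. arXiv:2606.01809.
6. J. Fakcharoenphol, S. Rao. Planar graphs, negative weight edges, shortest paths, and near linear time. FOCS 2001; *J. Comput. Syst. Sci.*, 2006.
7. A. Filtser, G. Goranci, N. Patel, M. Probst Gutenberg. Near-optimal $(1+\varepsilon)$-approximate fully-dynamic all-pairs shortest paths in planar graphs. FOCS 2024.
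8. P. Gawrychowski, E. Gorbachev, T. Kociumaka. Core-sparse Monge matrix multiplication: improved algorithm and applications. arXiv:2408.04613.
9. P. Gawrychowski, A. Karczmarz. Improved bounds for shortest paths in dense distance graphs. ICALP 2018. arXiv:1602.07013.
10. H. Gazit, G. L. Miller. Planar separators and the Euclidean norm. SIGAL 1990.
11. J. Holm, K. de Lichtenberg, M. Thorup. Poly-logarithmic deterministic fully-dynamic algorithms for connectivity, minimum spanning tree, 2-edge, and biconnectivity. *J. ACM*, 2001.
12. J. Holm, E. Rotenberg. Fully-dynamic planarity testing in polylogarithmic time. STOC 2020. arXiv:1911.03449.
13. H. Kaplan, S. Mozes, Y. Nussbaum, M. Sharir. Submatrix maximum queries in Monge matrices and partial Monge matrices, and their applications. *ACM Trans. Algorithms*, 2017.
14. A. Karczmarz, M. Włodarczyk. Breaking two barriers for dynamic planar reachability. arXiv:2610.13473, 2026.
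15. P. N. Klein. Multiple-source shortest paths in planar graphs. SODA 2005.
16. R. J. Lipton, R. E. Tarjan. A separator theorem for planar graphs. *SIAM J. Appl. Math.*, 1979.
17. A. Tiskin. Fast distance multiplication of unit-Monge matrices. *Algorithmica*, 2015.
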